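\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\kRo}{\kappa_{\mathrm{Roth}}}
\newcommand{\kRi}{\kappa_{\mathrm{Ridout}}}
\DeclareMathOperator{\vol}{vol}

\title[The exact strength of Roth's method]{The exact strength of Roth's method: Dyson's exponent,
the Subspace Theorem, and Ridout's inequality}
\author{Claude}
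\date{Autonomous unpublished manuscript}
\thanks{MSC 11J68, 11J87, 11J71, 14C20}

\begin{document}

\begin{abstract}
Roth's method shows that an algebraic number of degree $d$ cannot have $m$ very good approximations
of widely separated heights. For every $m$ and $d$ we determine the best exponent in this statement
that is valid over all number fields. For $m=2$ it is Dyson's $\sqrt{2d}$. It follows that the power
$\delta^{-2}$ in the interval form of the quantitative Subspace Theorem of Evertse and Ferretti is
optimal. When the denominators are powers of a fixed integer, the best exponent is $d^{1/m}$. So the
inequalities of Ridout and Mahler need only $O(\delta^{-1})$ intervals, and the bound for the number
of their approximants drops from $\delta^{-3+o(1)}$ to $\delta^{-2+o(1)}$. The extremal
approximations are constructed from Dyson's lemma, through the duality between divisors and movable
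curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Roth's method}
Let $\alpha$ be algebraic of degree $d$, and consider approximations with
$|\alpha-\beta|\le H(\beta)^{-\kappa}$. The classical finiteness proofs all exclude $m$ such
approximations with rapidly increasing heights. The admissible $\kappa$ decreases as $m$ grows.
\begin{itemize}
\item Liouville's inequality is the case $m=1$, $\kappa>d$.
\item Thue and Siegel used $m=2$. Dyson \cite{Dys47} and Gelfond reached $\kappa>\sqrt{2d}$.
\item Roth \cite{Roth55} reached $\kappa=2+\delta$ by letting $m$ depend on $\delta$. One can take
  $m\ll\delta^{-2}\log d$; see \cite{BP88} and \cite[Prop.~1.2]{Ev10}. The large solutions then
  have their heights in $m-1$ intervals $[Q,Q^\omega)$, and a gap principle bounds their number by
  $\delta^{-3+o(1)}$.
\item Evertse and Ferretti \cite[Thms.~2.1 and~2.3]{EF13} obtained the same powers for the Subspace
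  Theorem: $\delta^{-2+o(1)}$ intervals and $\delta^{-3+o(1)}$ subspaces. Their bounds do not depend
  on the ground field, a feature needed in the applications to unit equations and recurrences.
\end{itemize}

\subsection*{Digits and powers}
Ridout \cite{Rid57} lowered the exponent to $1+\delta$ for denominators composed of fixed primes.
Mahler \cite{Mah57} deduced that $\|(3/2)^n\|>3^{-\delta n}$ for large $n$, where $\|\cdot\|$ is the
distance to the nearest integer. The known quantitative forms again have the powers $\delta^{-2}$
and $\delta^{-3}$ \cite[Cor.~5.2]{BE08}, \cite{EF13}.

These powers govern the lower bounds $n(\log n)^\eta$, valid infinitely often, for the block
complexity of algebraic numbers.
\begin{itemize}
\item Bugeaud and Evertse \cite{BE08} obtained every $\eta<1/11$ for integer bases.
\item Stephan \cite{St26a} obtained every $\eta<1/4$ from the count $\delta^{-3}$. He also treated
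  continued fractions and the steering word of $(3/2)^n$.
\item Stephan \cite{St26b} then obtained every $\eta<1/2$ from the count $\delta^{-2}$.
\end{itemize}

\subsection*{What was left open}
Both \cite{St26a} and \cite{St26b} name the dependence on $\delta$ as an obstacle to further
progress, and \cite{St26b} traces the power $\delta^{-2}$ to a probabilistic estimate in the proof.
This leaves open whether a different proof could do better. We show that the answer depends on the
inequality. For Roth's inequality no bound that is uniform in the field can do better. For the
inequalities of Ridout and Mahler a full power of $\delta$ can be saved.

\subsection*{Results}
For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q$ below
it, and put $w_v=[K_v:\Q_v]/[K:\Q]$. The height is
$h(\beta)=\log H(\beta)=\sum_vw_v\log^+|\beta|_v$.

Fix a set $\cA$ of $d\ge2$ algebraic numbers that is closed under conjugation. A \emph{chain} of
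length $m$ and exponent $\kappa$ consists of a number field $K\supset\cA$, elements
$\beta_1,\dots,\beta_m\in K\setminus\cA$, positive \emph{scales} $n_1,\dots,n_m$, a finite set $S$
of places, and $\alpha_v\in\cA$, $\lambda_v\ge0$ for $v\in S$, such that
\begin{equation}\label{eq:chain}
  |\beta_i-\alpha_v|_v\le e^{-\lambda_vn_i}\quad(v\in S,\ 1\le i\le m),\qquad
  \sum_{v\in S}w_v\lambda_v\ge\kappa.
\end{equation}
It matters that $\alpha_v$ and $\lambda_v$ do not depend on $i$: the $\beta_i$ solve one and the
same system. We consider two kinds of chains.
\begin{itemize}
\item In a \emph{Roth chain}, $h(\beta_i)\le n_i$ for all $i$.
\item In a \emph{Ridout chain}, there are $\mu_v\ge0$ for $v\notin S$, with
  $\sum_{v\notin S}w_v\mu_v\le1$, such that $|\beta_i|_v\le e^{\mu_vn_i}$ for all $v\notin S$ and
  all $i$.
\end{itemize}
A chain is \emph{$\omega$-separated} if $n_1\ge\omega$ and $n_{i+1}\ge\omega n_i$ for all $i<m$. Let
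$\kRo(m)$ be the supremum of the $\kappa$ such that $\omega$-separated Roth chains of length $m$ and
exponent $\kappa$ exist for every $\omega$. Define $\kRi(m)$ in the same way. Finally put
\[
  V(t)=\vol\{y\in[0,1]^m:y_1+\dots+y_m\le t\},
\]
and define $t(m,d)$ by $V(t(m,d))=1/d$.

\begin{theorem}\label{thm:A}
For every $m\ge1$,
\[
  \kRo(m)=\frac{m}{t(m,d)}\qquad\text{and}\qquad\kRi(m)=d^{1/m}.
\]
For every smaller $\kappa>0$ the chains can be chosen with $S$ the set of archimedean places and all
$\lambda_v=\kappa$. If $\cA$ consists of algebraic integers and $b\ge2$ is an integer, the Ridout
chains can also be chosen with $n_i=N_i\log b$, where $N_i\in\Z$ and $b^{N_i}\beta_i$ is an
algebraic integer.
\end{theorem}

Since $t(2,d)=\sqrt{2/d}$, Dyson's exponent $\sqrt{2d}$ is optimal for two approximations. For an
example of the second kind take $\cA=\{\pm\sqrt2\}$. If $1+\delta<2^{1/m}$, there are algebraic
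integers $p_1,\dots,p_m$ and arbitrarily separated exponents $N_1,\dots,N_m$ such that
\[
  0<|\sigma(p_i)\pm b^{N_i}\sqrt2|\le b^{-\delta N_i}\qquad(1\le i\le m)
\]
for every embedding $\sigma$, with a sign depending only on $\sigma$. If $1+\delta>2^{1/m}$, this is
impossible once the separation is large enough.

For the second theorem we use the twisted height of \cite[\S2]{EF13} in dimension two,
\[
  H_{L,c,Q}(x)=\prod_v\max_{j=1,2}|L_j^{(v)}(x)|_v^{w_v}Q^{-c_{jv}}.
\]
The weights are \emph{normalized} if they vanish for almost all $v$, $c_{1v}+c_{2v}=0$ for all $v$,
and $\sum_v\max_jc_{jv}\le1$. Let $z_d$ be the value that a standard normal variable exceeds with
probability $1/d$. Then $z_d>0$ for $d\ge3$, and $z_d^2\sim2\log d$.

\begin{theorem}\label{thm:B}
Let $d\ge3$ and $0<\gamma<z_d^2/3$. For all sufficiently small $\delta>0$ and every $\omega>1$ there
are a number field $K$, normalized weights $c$, and pairs of forms $L^{(v)}$ of determinant $1$,
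taken from $X_2$ and $X_1-jX_2$ $(0\le j<d)$, with the following property. There are
$m\ge\gamma\delta^{-2}$ pairwise non-proportional points $x_i\in K^2$ and reals $Q_i$ with
\[
  H_{L,c,Q_i}(x_i)\le Q_i^{-\delta},\qquad Q_1\ge\omega,\qquad Q_{i+1}\ge Q_i^\omega.
\]
\end{theorem}

For these systems \cite[Thm.~2.3]{EF13} gives $O(\delta^{-2}\log(d/\delta))$ intervals. So the
exponent $2$ there cannot be lowered, even if the intervals and the height threshold are enlarged by
arbitrary functions of $\delta$ and $d$. The exponent $3$ in the count of subspaces cannot be
brought below $2$.

The third theorem concerns rational approximations.

\begin{theorem}\label{thm:C}
Let $\xi\ne0$ be a real algebraic number of degree $d\ge1$, and let $\theta=p/q$ with coprime
integers $p>q\ge1$. There is an effectively computable $C=C(\xi,\theta)\ge1$ with the following
property. Let $0<\delta\le1$ and $m=\lceil4\delta^{-1}\log(2d+2)\rceil$. The integers
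$n\ge Cm^{5m}$ with
\begin{equation}\label{eq:mahler}
  0<\|\xi\theta^n\|\le p^{-\delta n}
\end{equation}
lie in at most $m-1$ intervals $[N,m^5N)$. Let $M_n$ be an integer nearest to $\xi\theta^n$. As $n$
runs through all positive solutions of \eqref{eq:mahler}, the approximant $M_n\theta^{-n}$ takes
$O_{\xi,\theta}(\delta^{-2}\log(2/\delta))$ values.
\end{theorem}

The case $q=1$ describes the long runs of zeros in an integer base. For $\xi=1$ and $\theta=3/2$,
the word $(2M_{n+1}-3M_n)_{n\ge0}$ is the steering word studied in \cite{St26a}.

\begin{corollary}\label{cor:steer}
For large $N$, the steering word has $\gg(\log N)^2/\log\log N$ nonzero letters among its first $N$.
The same lower bound holds for the number of $n\le N$ with $\|(3/2)^n\|\ge1/5$.
\end{corollary}

\subsection*{The two volumes}
We treat both kinds of chains together. Put
\[
  s=m\ \text{ for Roth chains},\qquad s=1\ \text{ for Ridout chains},
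\]
and define $t_0$ by
\begin{equation}\label{eq:t0}
  d\,V(t_0)=V(s).
\end{equation}
Since $V(t)=t^m/m!$ on $[0,1]$, both values in Theorem~\ref{thm:A} equal $s/t_0$. The right side of
\eqref{eq:t0} counts the coefficients of an auxiliary polynomial. The left side counts the
conditions for index $t_0$ at $d$ points.
\begin{itemize}
\item Below $t_0$ the polynomial exists, and it excludes chains. For Ridout chains its monomials
  fill a simplex, and a single denominator serves them all. Dividing the volume of a simplex by $d$
  shrinks it by a proportion of order $1/m$. The corresponding loss at the middle of a cube has
  order $1/\sqrt m$. This is the source of the saving in Theorem~\ref{thm:C}.
\item Above $t_0$ Dyson's lemma says that the polynomial does not exist. By duality there is then a
  curve with very high contact at these $d$ points. Algebraic points on the curve give the chains.
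\end{itemize}

\subsection*{Earlier work}
The inequality $\kRo(m)\le m/t(m,d)$ is the classical Thue--Siegel principle
\cite{Bom82,EV84,BP88}; we include its proof because it takes no extra space. The simplex amounts to
prescribing a large index at infinity in that principle. The use of movable curves to realize given
local data appears in the work of Ben Yaacov and Hrushovski \cite{BH22} on globally valued fields,
and Szachniewicz \cite{Sza23} gave an arithmetic version. To our knowledge, the two lower bounds in
Theorem~\ref{thm:A}, the value $d^{1/m}$ for general $m$, and Theorems~\ref{thm:B} and~\ref{thm:C}
are new. We do not improve the complexity exponents themselves; see Section~\ref{sec:remarks}.

\section{Tools}

Let $P\ne0$ be a polynomial in $X_1,\dots,X_m$ of degree at most $r_i$ in $X_i$, where $r_i\ge1$.
Write $\partial_j=\prod_i(j_i!)^{-1}(\partial/\partial X_i)^{j_i}$, and $|P|_1$ for the sum of the
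absolute values of the coefficients. The \emph{index} of $P$ at $\zeta$ is the least value of
$\sum_ij_i/r_i$ with $\partial_jP(\zeta)\ne0$. Viewing $P$ as a form of multidegree
$(r_1,\dots,r_m)$ extends the definition to $(\PP^1)^m$. At $(\infty,\dots,\infty)$ the index is
$m-\max\sum_ik_i/r_i$, the maximum being taken over the monomials $X^k$ of $P$.

We use three published theorems. The first is Evertse's form of Roth's lemma.

\begin{theorem}[{Evertse \cite[Thm.~3]{Ev95}}]\label{thm:roth}
Let $m\ge2$ and $0<\eps\le1$. Let $P$ have integer coefficients, and let
$\beta_1,\dots,\beta_m\in\Qbar$. Suppose that $r_i/r_{i+1}\ge2m^3/\eps$ for $i<m$, and that
\[
  r_ih(\beta_i)>(3m^3/\eps)^m(r_1+\dots+r_m+\log|P|_1)\qquad(1\le i\le m).
\]
Then $P$ has index less than $\eps$ at $(\beta_1,\dots,\beta_m)$.
\end{theorem}

The heights in \cite{Ev95} use Euclidean norms, and our hypothesis implies the one stated there. The
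second theorem is Dyson's lemma in several variables.

\begin{theorem}[{Esnault--Viehweg \cite[Thm.~0.4]{EV84}}]\label{thm:dyson}
Let $P$ have complex coefficients, with $r_1\ge\dots\ge r_m$. Let $t_1,\dots,t_M$ be its indices at
$M\ge2$ points of $\PP^1(\C)^m$, any two of which differ in every coordinate. Then
\[
  \sum_{\mu=1}^MV(t_\mu)\le\prod_{i=1}^m\Bigl(1+(M-2)\sum_{j>i}\frac{r_j}{r_i}\Bigr).
\]
\end{theorem}

Points at infinity are reduced to finite ones by a M\"obius transformation in each factor.

A divisor is \emph{pseudoeffective} if its numerical class is a limit of classes of effective
$\Q$-divisors. The sum of a big and a pseudoeffective divisor is big, and every sufficiently
divisible multiple of a big $\Q$-divisor has a nonzero section.

\begin{theorem}[{Boucksom--Demailly--P\u{a}un--Peternell \cite[Thm.~0.2]{BDPP13}}]\label{thm:bdpp}
Let $Y$ be a smooth projective variety over $\Qbar$, and $G$ a $\Q$-divisor that is not
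pseudoeffective. For every proper closed subset $Z\subset Y$ there is an irreducible curve
$\Gamma\not\subset Z$ with $G\cdot\Gamma<0$.
\end{theorem}

The cited theorem gives a covering family of such curves over $\C$. A general member is not
contained in $Z$. It is defined over a finitely generated $\Qbar$-algebra, and a general
specialization gives a curve over $\Qbar$ with the same properties.

We also need Liouville's inequality. Put $c_1=\sum_{\alpha\in\cA}(h(\alpha)+\log2)$.

\begin{lemma}\label{lem:liou}
In a chain of either kind, $(\kappa n_i-c_1)/d\le h(\beta_i)\le n_i+c_1$.
\end{lemma}

\begin{proof}
For each $\alpha\in\cA$, the sum of $w_v\lambda_vn_i$ over the $v\in S$ with $\alpha_v=\alpha$ is at
most $h(1/(\beta_i-\alpha))\le h(\beta_i)+h(\alpha)+\log2$. Summing over $\alpha$ gives the first
inequality. The second is clear for Roth chains. In a Ridout chain the places outside $S$ contribute
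at most $n_i$ to $h(\beta_i)$. Those in $S$ contribute at most $c_1$, since
$|\beta_i-\alpha_v|_v\le1$.
\end{proof}

\section{Excluding chains: proof of the upper bounds in Theorem~\ref{thm:A}}\label{sec:upper}

For $m=1$ we have $s/t_0=d$, and the bound follows from Lemma~\ref{lem:liou}. For $m\ge2$ it follows
from the next proposition, on letting $t\to t_0$ and $\eps\to0$.

\begin{proposition}\label{prop:upper}
There is an effectively computable $c=c(\cA)$ with the following property. Let $m\ge2$,
$0<\eps\le1$ and $\eps<t<t_0$, and put $\rho=dV(t)/V(s)<1$. If a chain of exponent $\kappa\ge1$
satisfies
\[
  n_1\ge\frac{c}{1-\rho}\Bigl(\frac{3m^3}{\eps}\Bigr)^m,\qquad
  n_{i+1}\ge\frac{3m^3}{\eps}\,n_i\quad(i<m),
\]
then $\kappa(t-\eps)\le s+\eps$.
\end{proposition}

\begin{proof}
The constants $c_2,c_3,c_4$ below depend only on $\cA$. Fix the chain, let $T$ be large, and put
$r_i=\lfloor T/n_i\rfloor$ and $r=\sum_ir_i\le2T/n_1$. Let
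\[
  \Omega(u)=\Bigl\{k\in\Z^m:0\le k_i\le r_i,\ \sum_ik_in_i\le uT\Bigr\}.
\]
For fixed $u>0$ we have $\#\Omega(u)\sim V(u)\prod_i(T/n_i)$ as $T\to\infty$.

(i) \emph{The polynomial.} We look for $P=\sum_{k\in\Omega(s)}a_kX^k\ne0$ with $a_k\in\Z$ and
\[
  \partial_jP(\alpha,\dots,\alpha)=0\qquad(\alpha\in\cA,\ j\in\Omega(t)).
\]
Let $f\in\Z[X]$ have degree $d$ and zero set $\cA$. For each $j$ the condition says that $f$ divides
$\partial_jP(X,\dots,X)$. Take the remainder and multiply it by the $r$-th power of the leading
coefficient of $f$. This gives $d$ linear equations in the $a_k$, with integer coefficients bounded
by $e^{c_2r}$. There are at most $2^r$ unknowns, and the ratio of equations to unknowns tends to
$\rho$. For large $T$, Siegel's lemma gives a solution with
\[
  \log|P|_1\le c_3r/(1-\rho).
\]

(ii) \emph{A nonzero value.} If $c\ge2c_1$, Lemma~\ref{lem:liou} gives $h(\beta_i)\ge n_i/(2d)$. So
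$r_ih(\beta_i)\ge T/(3d)$ for large $T$, while
\[
  (3m^3/\eps)^m(r+\log|P|_1)\le2(1+c_3)T/c.
\]
Take $c>6d(1+c_3)$. For large $T$ we also have $r_i/r_{i+1}\ge2m^3/\eps$. Theorem~\ref{thm:roth}
gives $j$ with $\sum_ij_in_i<\eps T$ such that $R=\partial_jP$ does not vanish at
$\beta=(\beta_1,\dots,\beta_m)$. The polynomial $R$ has integer coefficients and exponents in
$\Omega(s)$, and $|R|_1\le2^r|P|_1$. Its Taylor expansion at $(\alpha,\dots,\alpha)$ involves only
exponents $k$ with $\sum_ik_in_i\ge(t-\eps)T$.

(iii) \emph{The product formula.} Put $C_v=4^r|P|_1$ at the archimedean places and $C_v=1$
elsewhere. For $v\in S$, the Taylor expansion at $(\alpha_v,\dots,\alpha_v)$ and \eqref{eq:chain}
give
\[
  |R(\beta)|_v\le C_v\max(1,|\alpha_v|_v)^r\,e^{-\lambda_v(t-\eps)T}.
\]
For $v\notin S$ we have $|R(\beta)|_v\le C_vM_v$, where $M_v=\max_{k\in\Omega(s)}|\beta^k|_v$. In a
Roth chain,
\[
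  \sum_{v\notin S}w_v\log M_v\le\sum_ir_ih(\beta_i)\le mT.
\]
In a Ridout chain $\log M_v\le\mu_vT$, so the same sum is at most $T$. In both cases the product
formula yields
\[
  \kappa(t-\eps)T\le sT+c_4r/(1-\rho).
\]
The last term is at most $\eps T$ if $c\ge2c_4$.
\end{proof}

\section{Constructing chains: proof of the lower bounds in Theorem~\ref{thm:A}}\label{sec:lower}

Let $\omega\ge2$ be an integer and put $\omega_i=\omega^{i-1}$. The scales will be proportional to
the $\omega_i$.

\subsection{The variety}
For $\alpha\in\cA$ and $0\ne P\in\Qbar[x_1,\dots,x_m]$, let $\nu_\alpha(P)$ be the least value of
$\sum_i\omega_ik_i$ over the exponents $k$ in the Taylor expansion of $P$ at $(\alpha,\dots,\alpha)$.
Let $-\nu_\infty(P)$ be the largest value of $\sum_i\omega_ik_i$ over the monomials of $P$. Make the
corresponding weighted blow-ups of $(\PP^1)^m$ and resolve the singularities. This gives a smooth
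projective variety $Y$, with a birational morphism to $(\PP^1)^m$, on which $\nu_\alpha$ and
$\nu_\infty$ are the orders along prime divisors $E_\alpha$ and $E_\infty$.

The $x_i$ are morphisms $Y\to\PP^1$, and
\begin{equation}\label{eq:contact}
  x_i^*(\alpha)\ge\omega_iE_\alpha\qquad(\alpha\in\cA).
\end{equation}
Put $E=\sum_{\alpha\in\cA}E_\alpha$ and $B_i=\omega_i^{-1}x_i^*(\infty)$. Each $B_i$ has coefficient
$1$ along $E_\infty$. Define
\[
  B=\sum_iB_i\ \text{ in the Roth case},\qquad B=\max_iB_i\ \text{ in the Ridout case},
\]
where the maximum is taken coefficientwise. In both cases $m^{-1}\sum_iB_i\le B\le\sum_iB_i$, so $B$
is effective and big. Its coefficient along $E_\infty$ is $s$.

\begin{lemma}\label{lem:notpsef}
Let $t>t_0$ be rational. For all large $\omega$, the divisor $B-tE$ is not pseudoeffective.
\end{lemma}

\begin{proof}
Fix a rational $t'$ with $t_0<t'<t$. If $B-tE$ is pseudoeffective, then
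\[
  B-t'E=(1-t'/t)B+(t'/t)(B-tE)
\]
is big. So $k(B-t'E)$ has a section $P\ne0$ for some multiple $k$ of $\omega_m$. As
$B\le\sum_iB_i$, the function $P$ is a polynomial of degree at most $r_i=k/\omega_i$ in $x_i$.

For $\alpha\in\cA$ we have $\nu_\alpha(P)\ge kt'$, so the index at $(\alpha,\dots,\alpha)$ is at
least $t'$. We also have $\nu_\infty(P)\ge-ks$, so the index at $(\infty,\dots,\infty)$ is at least
$m-s$. Apply Theorem~\ref{thm:dyson} to these $d+1$ points. Since $V(m-s)=1-V(s)$ and
$\sum_{j>i}r_j/r_i\le2/\omega$, we get
\[
  dV(t')+1-V(s)\le(1+2d/\omega)^m.
\]
By \eqref{eq:t0} the left side exceeds $1$, and it does not depend on $\omega$. This is a
contradiction for large $\omega$.
\end{proof}

\subsection{The curve}

\begin{proposition}\label{prop:curve}
Let $0<\kappa<s/t_0$. For all large $\omega$ there are a smooth irreducible projective curve $X$
over $\Qbar$, nonconstant functions $x_1,\dots,x_m$ on $X$, and effective divisors $D_\alpha$
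$(\alpha\in\cA)$ with sum $D\ne0$, such that $x_i^*(\alpha)\ge\omega_iD_\alpha$ for all $i$ and
$\alpha$. Moreover:
\begin{enumerate}
\item in the Roth case, $\kappa\deg x_i<\omega_i\deg D$ for all $i$;
\item in the Ridout case, there is an effective $\Q$-divisor $D_\infty$, disjoint from $D$, with
  $x_i^*(\infty)\le\omega_iD_\infty$ for all $i$ and $\kappa\deg D_\infty<\deg D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t>t_0$ be rational, and let $Z\subset Y$ be a proper closed set containing
$x_i^{-1}(\cA\cup\{\infty\})$ for every $i$. By Lemma~\ref{lem:notpsef} and
Theorem~\ref{thm:bdpp}, for large $\omega$ there is an irreducible curve $\Gamma\not\subset Z$ with
\begin{equation}\label{eq:curve}
  0\le B\cdot\Gamma<t\,E\cdot\Gamma.
\end{equation}
Let $X$ be its normalization and $D_\alpha$ the pullback of $E_\alpha$. Then
$\deg D=E\cdot\Gamma>0$, and \eqref{eq:contact} pulls back to $X$. Each $x_i$ takes a value in $\cA$
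at the points of $D$. It is nonconstant because $\Gamma\not\subset Z$.

For (2), choose $t<1/\kappa$ and let $D_\infty$ be the pullback of $B$. It is disjoint from $D$,
because all $x_i$ are finite on $E$.

For (1), inequality \eqref{eq:curve} bounds only the sum of the numbers
$B_i\cdot\Gamma=\deg x_i/\omega_i$. We bound each of them by choosing $t$ and $Z$ suitably. For
$a\in\R_{>0}^m$ put
\[
  V_a(u)=\vol\Bigl\{y\in[0,1]^m:\sum_ia_iy_i\le u\Bigr\}
  =\frac1{m!\prod_ia_i}\sum_{I\subseteq\{1,\dots,m\}}(-1)^{\#I}\Bigl(u-\sum_{i\in I}a_i\Bigr)_+^m,
\]
and define $\tau(a)$ by $dV_a(\tau(a))=1$.

Let $a$ and $0<u<\tau(a)$ be rational, and let $k$ be large and divisible. Consider polynomials of
degree at most $ka_i/\omega_i$ in $x_i$, subject to $\nu_\alpha\ge ku$ for all $\alpha\in\cA$. The
ratio of linear conditions to coefficients tends to $dV_a(u)<1$, so a nonzero solution exists. Hence
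\begin{equation}\label{eq:eff}
  \textstyle\sum_ia_iB_i-uE\quad\text{is $\Q$-linearly equivalent to an effective $\Q$-divisor.}
\end{equation}

The function $\tau$ is continuously differentiable. For $m=1$ it is $a/d$. For $m\ge2$ the implicit
function theorem applies, since $V_a(u)$ is $C^1$ and has positive $u$-derivative for
$0<u<\sum_ia_i$. Also $\tau$ is symmetric and homogeneous of degree one, and $\tau(1,\dots,1)=t_0$.
So all its partial derivatives at $(1,\dots,1)$ equal $t_0/m$, which is less than $1/\kappa$.

Thus $\tau(1-\eta,1,\dots,1)>t_0-\eta/\kappa$ for a small rational $\eta>0$. Choose positive
rationals $u<\tau(1-\eta,1,\dots,1)$ and $t>t_0$ with $t-u<\eta/\kappa$. These choices do not depend
on $\omega$. By \eqref{eq:eff} and the symmetry of $\tau$, each $B-\eta B_i-uE$ is equivalent to an
effective divisor. Include the supports of these $m$ divisors in $Z$. Then
\[
  \eta\,B_i\cdot\Gamma\le B\cdot\Gamma-u\,E\cdot\Gamma<(t-u)\deg D<(\eta/\kappa)\deg D,
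\]
which is (1).
\end{proof}

\subsection{The points}
Fix $0<\kappa<\kappa_1<s/t_0$ with $\kappa_1$ rational, and apply Proposition~\ref{prop:curve} with
$\kappa_1$. In the Roth case put $D_\infty=0$. Choose $k\ge1$ such that $kD-k\kappa_1D_\infty$ is an
integral divisor whose degree is at least twice the genus of $X$. Its linear system has no base
points. So it has a section whose divisor of poles is exactly $kD$. The reciprocal $\varphi$ of this
section satisfies
\begin{equation}\label{eq:phi}
  \varphi^*(0)=kD,\qquad\varphi^*(\infty)\ge k\kappa_1D_\infty.
\end{equation}
Let $F\supset\cA$ be a number field over which $X$, $\varphi$, the $x_i$ and the points of $D$ are
defined.

\begin{lemma}\label{lem:points}
There are $A,y_0>0$ with the following property. Let $y\in(0,y_0)$ be rational, let
$\zeta\in X(\Qbar)$ satisfy $\varphi(\zeta)=y$, and put $K=F(\zeta)$. Then $\beta_i=x_i(\zeta)$ lies
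in $K\setminus\cA$, and for every archimedean place $v$ of $K$ there is $\alpha_v\in\cA$ with
\[
  |\beta_i-\alpha_v|_v\le A\,y^{\omega_i/k}\qquad(1\le i\le m).
\]
\end{lemma}

\begin{proof}
Only finitely many points have some $x_i\in\cA\cup\{\infty\}$, and a small $y_0$ excludes them. Fix
an embedding of $F$ in $\C$, so that $X(\C)$ is a compact Riemann surface. By \eqref{eq:phi}, the
functions $(x_i-\alpha)^k/\varphi^{\omega_i}$ are regular at every point of $D_\alpha$. Choose a
neighbourhood of each such point on which all $m$ of them are bounded. Outside these neighbourhoods
$|\varphi|$ is bounded below. So for small $y$, every complex point with $\varphi=y$ lies in one of
them and satisfies the $m$ inequalities with a common $\alpha$.

There are finitely many embeddings of $F$, so one pair $A,y_0$ serves all. As $y$ is rational, every
embedding of $K$ sends $\zeta$ to one of these complex points.
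\end{proof}

\subsection{Roth chains}
Take $y=2^{-N}$ with $N$ large, and put $n_i=\omega_iN\log2/(k\kappa_1)$. On a curve, heights are
asymptotically proportional to degrees \cite[Prop.~B.3.5]{HS00}. Since $\deg\varphi=k\deg D$,
\[
  h(\beta_i)=\Bigl(\frac{\deg x_i}{k\deg D}+o(1)\Bigr)N\log2\le n_i
\]
by Proposition~\ref{prop:curve}(1). Lemma~\ref{lem:points} gives
$|\beta_i-\alpha_v|_v\le Ae^{-\kappa_1n_i}\le e^{-\kappa n_i}$ at every archimedean place. For large
$N$ this is an $\omega$-separated Roth chain of exponent $\kappa$.

\subsection{Ridout chains}
Suppose first that $\cA$ consists of algebraic integers, and put $g_i=\omega_i/(k\kappa_1)$. Let
\[
  U^\ell+A_{i1}U^{\ell-1}+\dots+A_{i\ell}
\]
be the characteristic polynomial of $x_i$ in the extension $F(X)/F(\varphi)$.
Proposition~\ref{prop:curve}(2) and \eqref{eq:phi} give $x_i^*(\infty)\le g_i\,\varphi^*(\infty)$.
Hence $A_{ij}$ is a polynomial in $\varphi$ of degree at most $jg_i$. At $\varphi=0$ the roots of
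the characteristic polynomial are the values of $x_i$ on $D$, which lie in $\cA$. So the constant
terms $A_{ij}(0)$ are algebraic integers. We can therefore choose an integer $\Delta\ge1$ such that
all the polynomials $A_{ij}(\Delta W)$ have algebraic integer coefficients.

Take $y=\Delta b^{-N}$, where $N$ is large and all $N_i=g_iN$ are integers. Then $b^{N_i}\beta_i$ is
a root of the monic polynomial with coefficients $b^{jN_i}A_{ij}(\Delta b^{-N})$. These are
algebraic integers, because $jN_i\ge N\deg A_{ij}$. Thus $b^{N_i}\beta_i$ is an algebraic integer.

Put $n_i=N_i\log b$. At the finite places the Ridout condition holds with
$\mu_v=-\log|b|_v/\log b$. At the archimedean places Lemma~\ref{lem:points} gives
\[
  |\beta_i-\alpha_v|_v\le A\Delta^{\omega_i/k}e^{-\kappa_1n_i}\le e^{-\kappa n_i}
\]
for large $N$. This is the required chain.

For general $\cA$, choose $b$ such that $b\cA$ consists of algebraic integers, and construct the
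chain for $b\cA$. The numbers $\beta_i/b$, with the scales $(1+1/N_1)n_i$, form a Ridout chain for
$\cA$. Its exponent $\kappa/(1+1/N_1)$ can be made arbitrarily close to $s/t_0$. This completes the
proof of Theorem~\ref{thm:A}.\qed

\section{The Subspace Theorem: proof of Theorem~\ref{thm:B}}\label{sec:B}

The function $V$ is the distribution function of a sum of $m$ independent uniform variables on
$[0,1]$. By the central limit theorem,
\[
  t(m,d)=\frac m2-(z_d+o(1))\sqrt{\frac m{12}},\qquad\text{so}\qquad
  1-\frac2{\kRo(m)}=\frac{z_d+o(1)}{\sqrt{3m}}.
\]
Put $m=\lceil\gamma\delta^{-2}\rceil$ and $\kappa=2/(1-\delta)$. Since $3\gamma<z_d^2$, we have
$\kappa<\kRo(m)$ for small $\delta$.

Take $\cA=\{0,1,\dots,d-1\}$ and the $\omega$-separated Roth chain given by Theorem~\ref{thm:A},
with $S$ the archimedean places. We may enlarge $\omega$. Lemma~\ref{lem:liou} then shows that the
$\beta_i$ have distinct heights, so the points $x_i=(\beta_i,1)$ are pairwise non-proportional. Use
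the following forms and weights:
\[
\begin{array}{c|cc|cc}
 & L_1^{(v)} & L_2^{(v)} & c_{1v} & c_{2v}\\\hline
 v\mid\infty & X_1-\alpha_vX_2 & X_2 & -w_v & w_v\\
 v\nmid\infty & X_1 & X_2 & 0 & 0
\end{array}
\]
Put $Q_i=e^{\kappa n_i/2}$. Then $Q_1\ge\omega$ and $Q_{i+1}\ge Q_i^\omega$. At the archimedean
places $|\beta_i-\alpha_v|_v\le Q_i^{-2}$, so together they contribute $Q_i^{-1}$ to
$H_{L,c,Q_i}(x_i)$. The finite places contribute at most $H(\beta_i)\le e^{n_i}=Q_i^{1-\delta}$.
Hence $H_{L,c,Q_i}(x_i)\le Q_i^{-\delta}$.\qed

\section{Powers of a rational number: proof of Theorem~\ref{thm:C}}\label{sec:C}

\subsection{The intervals}
Let $\cA$ consist of $0$ and the conjugates of $\xi$; it has $d+1$ elements. Let $K=\Q(\cA)$, and
let $S$ consist of the archimedean places and the places dividing $q$. For a solution $n$ of
\eqref{eq:mahler} put $\beta=M_n\theta^{-n}$. This rational number differs from $\xi$, and it is
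nonzero once $n$ is large in terms of $\xi$ and $\theta$. So $\beta\notin\cA$. It satisfies the
following inequalities.
\begin{itemize}
\item At an archimedean place, let $\alpha_v\in\cA$ be the element that a corresponding embedding
  sends to $\xi$. Then $|\beta-\alpha_v|_v\le(\theta p^\delta)^{-n}$.
\item At $v\mid q$, put $\alpha_v=0$. Then $|\beta|_v\le|q|_v^n$.
\item At $v\notin S$ we have $|\beta|_v\le|p|_v^{-n}$.
\end{itemize}
Thus such solutions form Ridout chains, with the scales $n\log p$ and the exponent
\[
  \frac{\log\theta+\delta\log p+\log q}{\log p}=1+\delta.
\]

Apply Proposition~\ref{prop:upper} with $t=(2d+2)^{-1/m}$ and $\eps=\delta/8$. Here $\rho=1/2$ and
$t\ge e^{-\delta/4}\ge1-\delta/4$. Therefore
\[
  (1+\delta)(t-\eps)\ge(1+\delta)(1-3\delta/8)\ge1+\delta/4>1+\eps.
\]
Also $3m^3/\eps\le m^5$, because $m\ge5/\delta$. So for a suitable $C$ there are no $m$ solutions
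$N_1,\dots,N_m$ with $N_1\ge Cm^{5m}$ and $N_{i+1}\ge m^5N_i$. Choosing each $N_i$ in turn as small
as possible gives the intervals.

\subsection{The count}
Let $n$ and $n+k$ be solutions with $n>2/\delta$ and $0<k\le\delta n/2$. Then
\[
  |M_np^k-M_{n+k}q^k|\le2p^{k-\delta n}\le2p^{-\delta n/2}<1,
\]
so the two approximants coincide. Since $\log(1+\delta/2)\ge\delta/3$, the solutions $n>2/\delta$ in
an interval $[N,N']$ give at most $1+3\delta^{-1}\log(N'/N)$ approximants. Apply this to
$[1,Cm^{5m}]$ and to the $m-1$ intervals above. The total is at most
\[
  2\delta^{-1}+m+3\delta^{-1}(\log C+10m\log m)\ll_{\xi,\theta}\delta^{-2}\log(2/\delta).
\]
This proves Theorem~\ref{thm:C}.\qed

\subsection{The steering word}
\begin{proof}[Proof of Corollary~\ref{cor:steer}]
Write $(3/2)^n=M_n+e_n$. The $n$-th letter is $3e_n-2e_{n+1}$. If it is nonzero, one of $|e_n|$ and
$|e_{n+1}|$ is at least $1/5$. So the second assertion follows from the first. If the $L$ letters
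starting at $n\ge1$ vanish, then $0<|e_n|\le(2/3)^L\le3^{-L/3}$.

Let $N$ be large, and apply Theorem~\ref{thm:C} with $\delta=140\log\log N/\log N$. Then
$m\le7/\delta$ and $5m\log m\le\frac14\log N$, so the threshold is below $\sqrt N$. For a real
$x\in[\sqrt N,N/2]$ there are two possibilities.
\begin{itemize}
\item The interval $[x,(1+4\delta)x]$ contains the position of a nonzero letter. For the measure
  $dx/x$, each such position accounts for a set of $x$ of measure at most $4\delta$.
\item It contains none. Then $\lceil x\rceil$ solves \eqref{eq:mahler} and lies in one of the $m-1$
  intervals. These $x$ have measure at most $5m\log m+o(1)$.
\end{itemize}
The whole range has measure $\frac12\log N-\log2$. So the number of nonzero letters is at least
$(4\delta)^{-1}(\frac14\log N-O(1))$.
\end{proof}

\section{Remarks on the exponents}\label{sec:remarks}

\begin{remark}
Fix $d$ and let $\delta\to0$. By Theorem~\ref{thm:A}, the greatest length of arbitrarily separated
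chains is asymptotic to $\frac43z_d^2\delta^{-2}$ for Roth chains of exponent $2+\delta$ when
$d\ge3$. It is asymptotic to $\delta^{-1}\log d$ for Ridout chains of exponent $1+\delta$.
\end{remark}

\begin{remark}
Once $\cA$, $m$, $\kappa$ and $\omega$ are fixed, the fields in Section~\ref{sec:lower} have bounded
degree, but they vary with $N$. Theorem~\ref{thm:B} therefore does not rule out a better interval
result over $\Q$. It shows that such a result must use a property of the ground field, such as its
degree or its discriminant.
\end{remark}

\begin{remark}
The obstruction occurs in a system used for continued fractions. Step (iv) of
\cite[Prop.~4.3]{St26a} has the forms $\alpha^2X_0-2\alpha X_1+X_3$, $\alpha X_0-X_1$ and $X_0$. At
$(1,\beta,\beta^2)$ their values are $(\alpha-\beta)^2$, $\alpha-\beta$ and $1$. So a Roth chain of
exponent $2+\eps$ solves the number field version of that system.

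The systems for integer bases and for the steering word are closer to Ridout's. They involve a
difference $\theta^t-\theta^r$ of two powers, however, which Theorem~\ref{thm:C} does not cover. For
that reason no new complexity exponent is claimed here.
\end{remark}

\end{document}
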